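\documentclass[reqno,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{nremark}{Notational Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\caN}{\mathcal{N}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cond}{cond}
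\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Lebesgue Decomposition of Brown Measures of Polynomials in Free Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Brown measure of every matrix-valued polynomial in free selfadjoint or unitary variables, with arbitrary distributions, has a locally bounded planar density outside a real algebraic curve. We also treat $*$-free operators without eigenvalues, which need not be normal. The Brown measure of a scalar polynomial involving at least two of them consists of finitely many atoms, a part with a density on such a curve, and a part with a planar density.
\end{abstract}

\section{Introduction}

The Brown measure $\mu_T$, introduced in \cite{Brown}, replaces the eigenvalue distribution for a non-normal element $T$ of a finite von Neumann algebra. When $T$ is a polynomial in free variables, it is the natural candidate for the limiting spectrum of the same polynomial in independent random matrices. Belinschi, \'Sniady and Speicher \cite{BSS} gave an algorithm for it, based on the matrix-valued subordination of \cite{Voiculescu,BMS}. The algorithm produces $\mu_T$ as a weak limit of regularized densities, and leaves open what kind of measure the limit is. This paper addresses that question for general polynomials and general distributions.

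Already for $T=a_1+\ii a_2$, with $a_1,a_2$ free and selfadjoint, the answer depends on the distributions. If both are standard semicircular, then $\mu_T$ is uniform on a disc. If $a_1^2=a_2^2=1$, then
\begin{equation}
T^2=\ii(a_1a_2+a_2a_1),
\end{equation}
so $\mu_T$ lives on the lines $\re z=\pm\im z$. We show that singular parts are always confined to an algebraic curve in this way, however irregular the distributions of the selfadjoint variables are.

Earlier results concern special polynomials or special variables. Brown measures were computed for $R$-diagonal operators in \cite{HL} and for a number of examples in \cite{BL}. Sums are understood when one summand is an imaginary multiple of a semicircular element \cite{HH}, is triangular elliptic \cite{BYZ}, or is $R$-diagonal \cite{BZ}. Lehner, Nica, Szpojankowski and Zhong \cite{LNSZ} treat $a_1+\ii a_2$ with $a_2$ free Poisson, under a condition on $a_1$. The closest work is that of Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ}. They prove that the Brown measure of a polynomial in semicircular variables has the whole spectrum as its support, and that it is absolutely continuous for nonconstant polynomials in circular variables without adjoints. Their analysis rests on the Dyson equation, which is special to semicircular families.

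In Theorem~\ref{thm:normal} we treat all matrix-valued $*$-polynomials in selfadjoint or unitary variables. In Theorem~\ref{thm:general} we treat polynomials in arbitrary $*$-free operators without eigenvalues, which extends the absolute continuity theorem of \cite{CKMYZ}. Both follow from Theorem~\ref{thm:pair}, a bound on the Laplacian of a Fuglede--Kadison determinant attached to two projections that are free over a finite-dimensional algebra.

The strategy comes from Ji's study \cite{Ji} of free multiplicative convolution, which builds on \cite{Bel08,Bel14,BES}. It has two steps. First, the subordination equations show that the Stieltjes transform can blow up only if there are atoms with $\mu(\{u\})+\nu(\{v\})\geq1$. Second, a Cauchy--Schwarz inequality bounds the product of the derivatives of the two subordination maps by one, and its equality case locates the exceptional points. We replace the condition on atoms by a condition on subspaces (Definition~\ref{def:stable}), and the Cauchy--Schwarz inequality by an identity for its defect (Lemma~\ref{lem:energy}). Equality now means that the two subspaces are isotropic for a common sesquilinear form, and this is what produces the curve.

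Two difficulties have no counterpart in \cite{Ji}. The subordination functions are matrices whose eigenvalues could degenerate at different rates. We rule this out by a properness argument of the kind used in geometric invariant theory \cite{King}; see \cite{MS} for a related use of operator capacity. Also, a polynomial need not satisfy the condition on subspaces, so its linearization must first be factored over algebraic functions of $z$. This step and the form condition have analogues in the irreducible blocks and the no-intertwiner condition of \cite{CKMYZ}.

Section 2 collects the facts on determinants and subordination that we need, and Section 3 states the results. We prove Theorem~\ref{thm:pair} in Section 4, and Theorems~\ref{thm:normal} and \ref{thm:general} in Section 5.

\begin{nremark}
The operators $a_j$ are bounded elements of a von Neumann algebra $\caM$ with a faithful normal tracial state $\tau$. On $M_d(\caM)$ we use the trace $\Tr$ with $\Tr1=d$. The rank $\rk$ of an operator is the trace of its range projection, and $\|\cdot\|_1,\|\cdot\|_2$ are the norms defined by $\Tr$. We put $p^\perp=1-p$ and $\cond y=\|y\|\|y^{-1}\|$.
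\end{nremark}

\begin{nremark}
A \emph{real algebraic curve} is the zero set in $\C=\mathbb{R}^2$ of a nonzero real polynomial. We write $\dd A$ for area, $\mathcal H^1$ for arc length, and $\Delta=4\partial\bar\partial$ for the Laplacian. The positive constants $c,C$ may change from line to line.
\end{nremark}

\section{Preliminaries}

\begin{definition}
For an element $y$ of a von Neumann algebra with a faithful normal finite trace, put $\ell(y)=\Tr\log|y|\in[-\infty,\infty)$. The Brown measure of $T\in M_N(\caM)$ is
\begin{equation}
\mu_T=\frac1{2\pi N}\Delta\,\ell(z-T).
\end{equation}
\end{definition}

We use the following standard properties \cite{Brown,HS}. We have $\ell(yy')=\ell(y)+\ell(y')$, and $\ell$ of a block triangular matrix is the sum of $\ell$ over its diagonal blocks. The function $\ell$ is monotone on positive operators, and it is harmonic along holomorphic families of invertible operators.

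In this section and in Section 4, $(\caN,\Tr)$ is such an algebra, $d=\Tr1$, and $\caB\subset\caN$ is a finite-dimensional unital $*$-subalgebra. The von Neumann subalgebras $\caN_1,\caN_2\supset\caB$ are free with amalgamation over $\caB$. The trace-preserving conditional expectations onto $\caB,\caN_1,\caN_2$ are $E,E_1,E_2$.

\begin{theorem}[Theorem 3.8 of \cite{Voiculescu}]\label{thm:voi}
Let $x_i\in\caN_i$ be selfadjoint and $\im\xi>0$. Then $E_1(x_1+x_2-\xi)^{-1}=(x_1+\omega)^{-1}$ for some $\omega\in\caB$.
\end{theorem}

The theorem is usually stated with the expectation onto $W^*(\caB,x_1)$. By freeness, this expectation agrees with $E_1$ on $W^*(\caB,x_1,x_2)$. We need the following version for positive operators. Determinant formulas like \eqref{eq:det} appear for special summands in \cite{BYZ,BZ,CKMYZ}.

\begin{proposition}\label{prop:subor}
Let $x_i\in\caN_i$ be positive and invertible, and put $G=E(x_1+x_2)^{-1}$. There are positive invertible $\omega_1,\omega_2\in\caB$, depending smoothly on $(x_1,x_2)$, such that, with $R_i=(\omega_i+x_i)^{-1}$,
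\begin{gather}
E_i(x_1+x_2)^{-1}=R_i,\qquad ER_i=G=(\omega_1+\omega_2)^{-1},\label{eq:subor}\\
\ell(x_1+x_2)=\ell(\omega_1+x_1)+\ell(\omega_2+x_2)-\ell(\omega_1+\omega_2),\label{eq:det}\\
E(x_1^{-1}+x_2^{-1})^{-1}=\omega_1-\omega_1G\omega_1.\label{eq:dual}
\end{gather}
\end{proposition}
\begin{proof}
Define $\omega_i=(E_i(x_1+x_2)^{-1})^{-1}-x_i$. It is smooth in $(x_1,x_2)$, and it lies in $\caB$ by Theorem~\ref{thm:voi} with $\xi\to0$. If $c\leq x_2\leq C$, then $c\leq\omega_1\leq C$, and symmetrically for $\omega_2$. Summing the identities $E[x_i(x_1+x_2)^{-1}]=E[x_iR_i]=1-\omega_iG$ gives \eqref{eq:subor}.

To prove \eqref{eq:det}, replace $x_1$ by $x_1+t$ with $t\geq0$. By \eqref{eq:subor} the right side is stationary in $\omega_1$ and $\omega_2$, so both sides have $t$-derivative $\Tr G$. As $t\to\infty$, $\omega_1$ stays bounded and $\omega_2\geq t$, so both sides equal $d\log t+o(1)$.

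Finally, $(x_1^{-1}+x_2^{-1})^{-1}=x_1-x_1(x_1+x_2)^{-1}x_1$. Its image under $E_1$ is $x_1-x_1R_1x_1=\omega_1-\omega_1R_1\omega_1$, which gives \eqref{eq:dual}.
\end{proof}

\begin{definition}\label{def:stable}
A \emph{pair} consists of projections $p_1\in\caN_1$ and $p_2\in\caN_2$ with $\Tr p_1+\Tr p_2=d$. It is \emph{stable} if
\begin{equation}\label{eq:stable}
\Tr(p_1\wedge e)+\Tr(p_2\wedge e)<\Tr e\qquad\text{for every projection }e\in\caB\setminus\{0,1\}.
\end{equation}
An \emph{invariant form} of the pair is a nonzero $\Xi\in\caB$ with $p_1\Xi p_1=p_2\Xi p_2=0$.
\end{definition}

\begin{lemma}\label{lem:schur}
Let $(p_1,p_2)$ and $(p_1',p_2')$ be stable pairs.
\begin{itemize}
\item[(i)] The pair $(p_1^\perp,p_2^\perp)$ is stable.
\item[(ii)] If $0\neq\Xi\in\caB$ maps the range of $p_i$ into that of $p_i'$ for $i=1,2$, then $\Xi$ is invertible and maps these ranges onto each other.
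\item[(iii)] The pair $(p_1,p_2)$ has an invariant form if and only if $(p_1^\perp,p_2^\perp)$ has one.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows from $\Tr(p^\perp\wedge e^\perp)=d-\Tr p-\Tr e+\Tr(p\wedge e)$. For (ii), let $e\neq1$ and $e'\neq0$ be the kernel and range projections of $\Xi$. Then
\[
\sum_i\Tr(p_i'\wedge e')\geq\sum_i\big(\Tr p_i-\Tr(p_i\wedge e)\big)\geq d-\Tr e=\Tr e'.
\]
Stability forces $e'=1$, so $\Xi$ is invertible. Hence $\Tr p_i\leq\Tr p_i'$, and equality holds because both sums are $d$. For (iii), apply (ii) with $p_i'=p_i^\perp$ and take the inverse of the form.
\end{proof}

The following familiar device turns $n$ free algebras into two.

\begin{lemma}\label{lem:free}
Let $\caA_1,\dots,\caA_n\subset\caM$ be free and let $d=d_1+\dots+d_n$. In $M_d(\caM)$, the algebras $\caN_1=\bigoplus_jM_{d_j}(\caA_j)$ and $\caN_2=M_d(\C)$ are free over $\caB=\bigoplus_jM_{d_j}(\C)$.
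\end{lemma}
\begin{proof}
A centered element of $\caN_2$ has zero diagonal blocks, and a centered element of $\caN_1$ has centered entries. Consider an alternating product of centered elements with at least one factor from $\caN_1$. Each of its entries is a linear combination of products of centered elements of the $\caA_j$ with consecutive indices distinct, and so has trace zero.
\end{proof}

\section{Main results}

Our first theorem places no restriction on the distributions.

\begin{theorem}\label{thm:normal}
Let $a_1,\dots,a_n$ be $*$-free, each selfadjoint or unitary, and let $T$ be an $N\times N$ matrix of $*$-polynomials in them. There is a real algebraic curve $\Sigma$ with the following properties.
\begin{itemize}
\item[(i)] On $\C\setminus\Sigma$, the measure $\mu_T$ has a locally bounded density with respect to area.
\item[(ii)] If the distributions of the $a_j$ have no singular continuous part, then $\mu_T|_\Sigma$ is the sum of a purely atomic measure and a measure absolutely continuous with respect to $\mathcal H^1$.
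\item[(iii)] If the distributions have no atoms, then $\Sigma$ can be chosen to depend only on the polynomials and on which variables are unitary.
\end{itemize}
\end{theorem}

The second theorem allows non-normal variables, whose own Brown measures may be arbitrarily singular.

\begin{theorem}\label{thm:general}
Let $a_1,\dots,a_n$ be $*$-free operators without eigenvalues. Let $Q\in\C\langle t_1,\dots,t_n\rangle$ involve at least two of the indeterminates, and put $T=Q(a_1,\dots,a_n)$.
\begin{itemize}
\item[(i)] There are a finite set $F$ and a real algebraic curve $\Sigma\supset F$ such that
\begin{equation}
\mu_T=\mu_T|_F+\sigma\,\mathcal H^1|_\Sigma+\rho\,\dd A,
\end{equation}
where $\sigma$ is locally bounded off $F$ and $\rho$ is locally bounded off $\Sigma$.
\item[(ii)] If for each $j$ the operators $a_j^{*r}a_j^{r'}$, $r,r'\geq0$, are linearly independent, then $\sigma=0$ and $\rho$ is locally bounded off $F$.
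\item[(iii)] If $\tau(\log|a_j-\lambda|)>-\infty$ for all $j$ and all $\lambda\in\C$, then $\mu_T$ has no atoms.
\end{itemize}
\end{theorem}

\begin{remark}\
\begin{itemize}
\item Theorem~\ref{thm:normal} covers matrices over the group algebra of any free product of cyclic groups. It also covers $*$-polynomials in $*$-free $R$-diagonal operators, since such an operator is distributed as a Haar unitary times a free positive operator. The example $T=a_1$ shows that (ii) needs its hypothesis.
\item In a finite von Neumann algebra every point of the spectrum is an approximate eigenvalue. A relation $\sum c_{rr'}a^{*r}a^{r'}=0$ therefore forces $\sum c_{rr'}\bar\lambda^r\lambda^{r'}=0$ on the spectrum of $a$. So Theorem~\ref{thm:general}(ii) applies whenever no $a_j$ has its spectrum on a real algebraic curve. Circular variables satisfy both (ii) and (iii), and we recover the absolute continuity theorem of \cite{CKMYZ}.
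\item We do not treat non-normal variables that have eigenvalues, and we make no claim about continuity or positivity of $\rho$.
\end{itemize}
\end{remark}

The analytic content of both theorems is the following statement, in the setting of Section 2.

\begin{theorem}\label{thm:pair}
Let $(p_1,p_2)$ be a stable pair. Let $h_i(z)\in\caN_i$ be holomorphic near $z_0$ with $h_i(z_0)=1$, and put
\begin{equation}
\Lambda(z)=\ell\big(h_1(z)p_1h_1(z)^*+h_2(z)p_2h_2(z)^*\big).
\end{equation}
Then $\Lambda$ is finite, subharmonic and Lipschitz near $z_0$. If the pair has no invariant form, then the distribution $\Delta\Lambda$ is a bounded function near $z_0$.
\end{theorem}

\section{Proof of Theorem \ref{thm:pair}}

For $0<\eta\leq1$ we regularize by setting
\begin{equation}\label{eq:reg}
x_i=h_i(p_i+\eta p_i^\perp)h_i^*,\qquad \Lambda_\eta=\ell(x_1+x_2).
\end{equation}
Let $G,\omega_i,R_i$ be as in Proposition~\ref{prop:subor}. We first compare the eigenvalues of these matrices, and then estimate the derivatives of $\Lambda_\eta$. All constants in this section are independent of $\eta$.

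\subsection{Stability bounds}

\begin{proposition}\label{prop:stab}
Put $D=G^{1/2}(\omega_1-\omega_1G\omega_1)G^{1/2}$. There are $\delta\in(0,1/2)$ and $C$ such that, whenever $\|h_i-1\|\leq\delta$ for $i=1,2$,
\begin{equation}
\Lambda_\eta\geq-C,\qquad\cond G\leq C,\qquad\cond D\leq C.
\end{equation}
\end{proposition}
\begin{proof}
Write $\tilde x_i=G^{1/2}x_iG^{1/2}$, $\tilde\omega_i=G^{1/2}\omega_iG^{1/2}$ and $\tilde R_i=(\tilde\omega_i+\tilde x_i)^{-1}$. Then $E\tilde R_i=1$, so
\[
\ell(1+\tilde x_i)\leq\ell(1+\tilde R_i^{-1})=\ell(\tilde\omega_i+\tilde x_i)+\ell(1+\tilde R_i)\leq\ell(\tilde\omega_i+\tilde x_i)+d.
\]
Put $y_i=p_ih_i^*Gh_ip_i$. Since $x_i\geq h_ip_ih_i^*$, we have $\ell(1+y_i)\leq\ell(1+\tilde x_i)$. Formula \eqref{eq:det} now gives
\begin{equation}\label{eq:upper}
\ell(1+y_1)+\ell(1+y_2)\leq\Lambda_\eta+\ell(G)+2d.
\end{equation}

We next bound the left side from below. Let $n(y,t)=\Tr1_{(t,\infty)}(|y|)$. Applied to $e^\perp$, stability says that $\rk(ep_1)+\rk(ep_2)>\Tr e$ for every projection $e\in\caB\setminus\{0,1\}$. These projections form a compact set on which $\Tr e$ is locally constant, and $n(y',t)\geq n(y,t+\|y-y'\|)$. Hence there are $\delta\in(0,1/2)$ and $\gamma>0$ such that, for all of them,
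\[
n(ep_1,2\delta)+n(ep_2,2\delta)\geq\Tr e+\gamma.
\]
For $e=0$ and $e=1$ the left side equals $\Tr e$.

Let $e_t=1_{(t,\infty)}(G)$. Since $y_i\geq t|e_th_ip_i|^2$, we have $n(y_i,\delta^2t)\geq n(e_tp_i,2\delta)$. Therefore
\[
n(y_1,\delta^2t)+n(y_2,\delta^2t)\geq\Tr e_t+\gamma\,1\big\{\|G^{-1}\|^{-1}\leq t<\|G\|\big\}.
\]
As $x_1+x_2\leq8$, we have $G\geq1/8$. Integrating against $\dd t/t$ over $[1/8,\infty)$ gives
\[
\ell(1+y_1)+\ell(1+y_2)\geq\ell(G)+\gamma\log\cond G-C.
\]
Comparison with \eqref{eq:upper} yields $\gamma\log\cond G\leq\Lambda_\eta+C$. Since $\Lambda_\eta\leq d\log8$, the first two bounds follow.

Finally, $\eta x_i^{-1}=(h_i^*)^{-1}(p_i^\perp+\eta p_i)h_i^{-1}$ has the form \eqref{eq:reg} for the stable pair $(p_1^\perp,p_2^\perp)$. After decreasing $\delta$, what we have just proved bounds the condition number of $E(x_1^{-1}+x_2^{-1})^{-1}$. By \eqref{eq:dual}, this bounds $\cond D$.
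\end{proof}

\subsection{Proof of Theorem \ref{thm:pair}}

Fix $\eta$ and a point $z$ near $z_0$. Put $\kappa=\|G(z)\|$ and $g=(G(z)/\kappa)^{1/2}$. Then $1/8\leq\kappa\leq2/\eta$, and $\|g^{\pm1}\|\leq C$ by Proposition~\ref{prop:stab}. We multiply the functions $x_i$ and $\omega_i$ on both sides by the constant matrix $G(z)^{1/2}$, and keep the same names. This changes $\Lambda_\eta$ by a constant. At the point $z$ we now have
\begin{equation}\label{eq:normal}
\omega_1+\omega_2=1,\quad ER_i=1,\quad D=\omega_1\omega_2,\quad x_i=\kappa k_i(p_i+\eta p_i^\perp)k_i^*,\quad k_i=gh_i.
\end{equation}
Moreover $\partial x_i=Y_ix_i$, where $Y_i=(\partial k_i)k_i^{-1}\in\caN_i$ is holomorphic and $\|Y_i\|\leq C$. By \eqref{eq:subor},
\begin{equation}\label{eq:grad}
\bar\partial\Lambda_\eta=\sum_i\Tr(R_ix_iY_i^*).
\end{equation}
Since $R_ix_i=1-R_i\omega_i$ and $\|R_i\|_1=d$, it follows that $|\bar\partial\Lambda_\eta|\leq C$.

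For the second derivative, put $X_i=(\partial\omega_i)\omega_i^{-1}\in\caB$. In the formulas below we drop the index $i$, and a prime denotes the other index. Thus $\omega'=1-\omega$. Define
\begin{gather*}
P=\omega^{1/2}R\omega^{1/2},\qquad J=P-\omega,\qquad\Pi=P-P^2,\qquad q=\omega^{1/2}(1-P)\omega^{1/2},\\
\alpha=\omega^{-1/2}X\omega^{1/2},\qquad\beta=\omega^{1/2}X'\omega^{-1/2},\qquad\caE=J\alpha-\beta J.
\end{gather*}
Then $0\leq P\leq1$ and $q=x-xRx=(\omega^{-1}+x^{-1})^{-1}$, and
\begin{equation}\label{eq:moments}
EP=\omega,\qquad Eq=D,\qquad EJ^2=D-E\Pi.
\end{equation}
For $b\in\caB$ put $\caK(b)=\omega^{-1/2}Pb(1-P)\omega^{1/2}$. Define $\epsilon\geq0$ by
\[
\epsilon^2=\sum_i\Big(\|\caE\|_2^2+\|\Pi^{1/2}\alpha\|_2^2+\|\beta\Pi^{1/2}\|_2^2\Big).
\]

\begin{lemma}\label{lem:energy}
We have
\begin{equation}\label{eq:energy}
\epsilon^2=2\re\sum_i\Tr\big(Y^*\caK(\beta)\big),\qquad
\partial\bar\partial\Lambda_\eta=\sum_i\Big(\Tr(RYqY^*)-\Tr\big(Y^*\caK(\alpha)\big)\Big).
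\end{equation}
\end{lemma}
\begin{proof}
Applying $\partial$ to $ER=(\omega+\omega')^{-1}$ gives $E[R(X\omega+Yx)R]=X\omega+X'\omega'$. As $ER=1$, this reads
\[
E[(R-1)X\omega(R-1)]=X'\omega'-E[RYxR].
\]
Multiply on both sides by $\omega^{1/2}$ and use $xR=1-\omega R$ to get
\[
E[J\alpha J]=\beta D-E[P\omega^{-1/2}Y\omega^{1/2}(1-P)].
\]
Expand $\|\caE\|_2^2$ and use \eqref{eq:moments}. The $i$th term of $\epsilon^2$ becomes
\begin{multline*}
\Tr(\alpha^*D\alpha)+\Tr(\beta D\beta^*)-2\re\Tr(\beta^*J\alpha J)\\
=\Tr(\omega'X\omega X^*)-\Tr(\omega X'\omega'X'^*)+2\re\Tr\big(Y^*\caK(\beta)\big).
\end{multline*}
The first two terms on the right cancel in the sum over $i$, which proves the first identity.

For the second identity, apply $\partial$ to \eqref{eq:grad}. We have $\partial Y^*=0$ and
\[
\partial(Rx)=RY(x-xRx)-RX\omega Rx=RYq-\caK(\alpha).\qedhere
\]
\end{proof}

Now introduce the two matrices
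\[
\Xi=X-X',\qquad\Theta=\omega'X\omega-\omega X'\omega'.
\]
Both only change sign when the indices are exchanged. The definition of $\caE$ can be rewritten in either of the forms
\begin{align}
P\alpha-\beta P&=\caE+\omega^{1/2}\Xi\omega^{1/2},\label{eq:I}\\
(1-P)\alpha-\beta(1-P)&=-\caE+\omega^{-1/2}\Theta\omega^{-1/2}.\label{eq:II}
\end{align}
Let $\nu$ be the least eigenvalue of $D$. Since $\omega\geq D$, Proposition~\ref{prop:stab} gives
\begin{equation}\label{eq:nu}
\|R\|\leq\|\omega^{-1}\|\leq\nu^{-1},\qquad\Tr q=\Tr D\leq C\nu.
\end{equation}

\begin{lemma}\label{lem:forms}
If $(p_1,p_2)$ has no invariant form and $z$ is close enough to $z_0$, then $\nu\|\Xi\|\leq C\epsilon$ and $\|\Theta\|\leq C\epsilon$.
\end{lemma}
\begin{proof}
Multiply \eqref{eq:I} on both sides by $(1-P)^{1/2}$, and \eqref{eq:II} on both sides by $P^{1/2}$. Each resulting term that involves $\alpha$ or $\beta$ contains a factor $\Pi^{1/2}\alpha$ or $\beta\Pi^{1/2}$. Hence, for $i=1,2$,
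\begin{equation}\label{eq:qR}
\Tr(q\Xi q\Xi^*)\leq3\epsilon^2,\qquad\Tr(R\Theta R\Theta^*)\leq3\epsilon^2.
\end{equation}
By \eqref{eq:normal}, \eqref{eq:nu} and the bounds on $\kappa$ and $k^{\pm1}$,
\begin{align*}
q&\geq k\big[C\nu^{-1}+\kappa^{-1}(p+\eta^{-1}p^\perp)\big]^{-1}k^*\geq c\nu\,kpk^*,\\
R&\geq(k^*)^{-1}\big[C+\kappa(p+\eta p^\perp)\big]^{-1}k^{-1}\geq c\,(k^*)^{-1}p^\perp k^{-1}.
\end{align*}
The traces in \eqref{eq:qR} are monotone in $q$ and in $R$. Therefore
\[
\nu\,\|p_ih_i^*(g\Xi g)h_ip_i\|_2\leq C\epsilon,\qquad
\|p_i^\perp h_i^{-1}(g^{-1}\Theta g^{-1})(h_i^*)^{-1}p_i^\perp\|_2\leq C\epsilon.
\]
By hypothesis and Lemma~\ref{lem:schur}(iii), both $\sum_i\|p_ibp_i\|_2$ and $\sum_i\|p_i^\perp bp_i^\perp\|_2$ are norms on the finite-dimensional space $\caB$. They stay bounded below by $c\|b\|$ when the factors $h_i$, which are close to $1$, are inserted. Since $\|g^{\pm1}\|\leq C$, the lemma follows.
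\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
Write $x_1+x_2=VV^*$, where $V$ is a holomorphic row with two entries. Then
\[
\partial\bar\partial\Lambda_\eta=\Tr\big[(VV^*)^{-1}(\partial V)\big(1-V^*(VV^*)^{-1}V\big)(\partial V)^*\big]\geq0.
\]
The functions $\Lambda_\eta$ decrease to $\Lambda$ as $\eta\downarrow0$. They are bounded below by Proposition~\ref{prop:stab}, and uniformly Lipschitz by \eqref{eq:grad}. This proves the first assertion.

Suppose now that there is no invariant form. It suffices to prove $\partial\bar\partial\Lambda_\eta\leq C$. Multiplying \eqref{eq:II} on the left by $P$ gives
\[
\caK(\beta)=\omega^{-1/2}(\Pi\alpha+P\caE)\omega^{1/2}-R\Theta.
\]
We have $\|\omega^{-1/2}P^{1/2}\|_2^2=\|R\|_1=d$. H\"older's inequality and Lemma~\ref{lem:forms} therefore give $\|\caK(\beta)\|_1\leq C\epsilon$. The first identity in \eqref{eq:energy} yields $\epsilon^2\leq C\epsilon$, so $\epsilon\leq C$.

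Multiplying \eqref{eq:I} on the right by $1-P$ gives
\[
\caK(\alpha)=\omega^{-1/2}\big(\beta\Pi+\caE(1-P)\big)\omega^{1/2}+\Xi q.
\]
Here $\|(1-P)^{1/2}\omega^{1/2}\|_2^2=\Tr q$. By \eqref{eq:nu} and Lemma~\ref{lem:forms},
\[
\|\caK(\alpha)\|_1\leq2\nu^{-1/2}\epsilon(\Tr q)^{1/2}+\|\Xi\|\Tr q\leq C.
\]
Also $\Tr(RYqY^*)\leq\|R\|\|Y\|^2\Tr q\leq C$. The second identity in \eqref{eq:energy} completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:normal} and \ref{thm:general}}

In this section the $a_j$ are $*$-free, and each of them is normal or has no eigenvalue. We put $\caA_j=W^*(a_j)$. After enlarging $\caM$, we may assume that it is a $\mathrm{II}_1$ factor.

Let $f_{j,\lambda}$ be the kernel projection of $a_j-\lambda$, and let $f_j^c=1-\sum_\lambda f_{j,\lambda}$. These projections are mutually orthogonal and commute with $a_j$. A \emph{partition} for $a_j$ consists of finitely many nonzero $f_{j,\lambda}$, called its atomic members, together with the complement of their sum if that is nonzero. For a member $f$ and a matrix $v$ over $\C[t]$,
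\begin{equation}\label{eq:rank}
\rk\big(v(a_j)f\big)=\tau(ff_j^c)\rk_{\C(t)}v+\sum_\lambda\tau(ff_{j,\lambda})\rk v(\lambda).
\end{equation}
This follows from the Smith normal form, since a nonzero polynomial in $a_j$ is injective on the range of $f_j^c$.

\subsection{Reduction to stable pairs}

A \emph{base} is a smooth connected affine complex algebraic curve $S$, with a regular map $\zeta:S\to\C$ that is locally biholomorphic and omits only finitely many values. We write $\caO$ for its ring of regular functions and $\K$ for its function field. To \emph{refine} $S$ is to pass to a finite cover and remove finitely many points. Any finitely many elements of the algebraic closure of $\K$ become regular after refining.

\begin{definition}
A \emph{system} of size $d$ over $S$ consists of:
\begin{itemize}
\item a decomposition $\C^d=\bigoplus_j\C^{d_j}$ and a partition for each $a_j$;
\item for each member $f$ of the $j$th partition, a $d_j\times k_f$ matrix $v_f$ over $\caO[t]$, independent of $t$ if $f$ is atomic;
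\item a $d\times k$ matrix $w$ over $\caO$, where $k+\sum_fk_f\tau(f)=d$.
\end{itemize}
For $s\in S$, let $\bv(s)$ be the matrix whose columns are those of all the $v_f(s,a_j)f$, each placed in the rows of $\C^{d_j}$. Put
\[
\bM(s)=[\bv(s),w(s)],\qquad L(s)=\tfrac12\ell\big(\bM(s)\bM(s)^*\big).
\]
The system is \emph{reduced} if each $v_f$ has a left inverse over $\caO[t]$ and $w$ has one over $\caO$.
\end{definition}

We regard $\bM$ as an operator defined on the range of $\diag(f\otimes1_{k_f},1_k)$. This projection has trace $d$, so it is equivalent to $1_d$. With this identification $\bM$ is square and $L=\ell(\bM)$, so the rules of Section 2 apply.

For a reduced system, let $p_1(s)$ and $p_2(s)$ be the range projections of $\bv(s)$ and $w(s)$. They form a pair in the setting of Lemma~\ref{lem:free}. We call the system \emph{stable} if it is reduced and this pair is stable for every $s\in S$.

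\begin{lemma}\label{lem:factor}
Suppose that the function $L$ of a system is finite almost everywhere. After refining $S$,
\begin{equation}\label{eq:factor}
L=\sum_rL_r+\sum_m\tau\big(f_m\log|a_{j_m}-\lambda_m|\big)+H.
\end{equation}
Here the sums are finite, the $L_r$ come from stable systems, $f_m$ is a member of a partition for $a_{j_m}$, the $\lambda_m\in\caO$ are nonconstant, and $H$ is harmonic.
\end{lemma}
\begin{proof}
We use induction on $d$ and refine $S$ whenever needed. Column operations on $v_f$ over $\K[t]$ (over $\K$ if $f$ is atomic), column operations on $w$ over $\K$, and changes of basis in $\bigoplus_j\K^{d_j}$ change $L$ by harmonic functions.

\emph{Step 1.} The matrices $v_f$ and $w$ have full column rank over $\K(t)$. Otherwise column operations produce a zero column, and $L\equiv-\infty$. By the Smith normal form, after column operations $v_f$ is a left invertible matrix times a diagonal matrix of nonzero polynomials. Split these polynomials into linear factors and remove them. Each factor $t-\lambda$ contributes $\tau(f\log|a_j-\lambda|)$ to $L$. All terms are locally bounded above, so a constant $\lambda$ contributes a finite constant. We may thus assume that the system is reduced.

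\emph{Step 2.} Let $U=\bigoplus_jU_j$ with $U_j\subset\C^{d_j}$, let $e\in\caB$ be the projection onto $U$, and put
\begin{align*}
\theta(s,U)&=\Tr(p_1(s)\wedge e)+\Tr(p_2(s)\wedge e)-\dim U\\
&=d-\dim U-\rk(e^\perp\bv(s))-\rk(e^\perp w(s)).
\end{align*}
Fix the dimensions of the $U_j$, with $0<\dim U<d$. Then $U$ ranges over a product $\mathrm{Gr}$ of Grassmannians. The ranks can be computed with the quotient map $\C^d\to\C^d/U$ in place of $e^\perp$. By \eqref{eq:rank}, $\theta$ is a uniform limit of functions on $S\times\mathrm{Gr}$ that are upper semicontinuous in the Zariski topology. Hence $\{\theta\geq0\}$ is Zariski closed.

Since $\mathrm{Gr}$ is projective, the image of this set in $S$ is finite or all of $S$. If it is finite for every choice of dimensions, then the system is stable after removing finitely many points, and we are done. This includes the case $d=1$. Otherwise $\{\theta\geq0\}$ contains a curve dominating $S$. After refining, there is then a regular family $U(s)$ with $\theta(s,U(s))\geq0$. After a change of basis, $U$ is a fixed coordinate subspace.

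\emph{Step 3.} Let $v_f''$ and $w''$ consist of the rows of $v_f$ and $w$ outside $U$, and let $r_f$ be the rank of $v_f''$ over $\K(t)$. Only finitely many $\lambda\in\C$ have $\rk_\K v_f''(\lambda)<r_f$. If such a $\lambda$ has $0\neq f_{j,\lambda}\leq f$, make $f_{j,\lambda}$ an atomic member of the partition, with matrix $v_f(\lambda)$. Once this is done, \eqref{eq:rank} gives $\rk(v_f''(s,a_j)f)=r_f\tau(f)$ for every member $f$ and all but countably many $s$.

Column operations make $k_f-r_f$ columns of $v_f''$ vanish, and likewise $k-\rk_\K w''$ columns of $w''$. After reordering,
\[
\bM=\begin{pmatrix}\bM'&*\\0&\bM''\end{pmatrix}.
\]
The block $\bM'$ has $\dim U$ rows. Its domain has dimension $\dim U+\theta$, where $\theta\geq0$ is the generic value of $\theta(s,U)$. If $\theta>0$, then $\bM'$ has a kernel and $L\equiv-\infty$. So $\theta=0$. Then $\bM'$ and $\bM''$ are the matrices of two smaller systems, and $L=L'+L''$. The induction hypothesis applies to both.
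\end{proof}

\begin{remark}\label{rem:formal}
Suppose that no $a_j$ has an eigenvalue. Then all partitions are trivial, and the proof uses no other information about the $a_j$. It consists of factorizations of square matrices of polynomials, and these remain valid when the $a_j$ are replaced by arbitrary complex $r\times r$ matrices. The two cases excluded by the finiteness of $L$ are cases in which $\bM$ would be singular at every such tuple of matrices.
\end{remark}

\subsection{The exceptional curve}

\begin{proposition}\label{prop:curve}
For a stable system, $L$ is finite, subharmonic and locally Lipschitz. Let $Z\subset S$ be the set where $(p_1(s),p_2(s))$ has an invariant form. Then $Z$ is a real algebraic set, and $\Delta L$ is locally bounded on $S\setminus Z$. If $Z$ has an interior point, then $L$ is harmonic on $S$.
\end{proposition}
\begin{proof}
Fix $s_0\in S$, and let $\bv^-$ and $w^-$ be the left inverses of $\bv(s_0)$ and $w(s_0)$ obtained from those of the $v_f$ and $w$. Put
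\[
h_1(s)=1+(\bv(s)-\bv(s_0))\bv^-\in\caN_1,\qquad h_2(s)=1+(w(s)-w(s_0))w^-\in\caN_2.
\]
Then $\bv(s)=h_1(s)\bv(s_0)$ and $w(s)=h_2(s)w(s_0)$. By the polar decompositions of $\bv(s_0)$ and $w(s_0)$, the function $2L$ differs by a constant from the function $\Lambda$ of Theorem~\ref{thm:pair} for the pair at $s_0$. That theorem gives the regularity assertions.

For $s,s'\in S$, consider the linear map on $\caB$ given by
\[
\Phi_{s',s}(\Xi)=\big(\bv(s')^*\Xi\bv(s),\ w(s')^*\Xi w(s)\big).
\]
Its values lie in a fixed finite-dimensional space. Its matrix entries are polynomials in regular functions of $s$ and conjugates of regular functions of $s'$. The set $Z$ is where $\Phi_{s,s}$ fails to be injective, so it is real algebraic.

Suppose that $Z$ has an interior point. The minors of $\Phi_{s',s}$ of order $\dim\caB$ are holomorphic in $(\bar s',s)$ and vanish on an open part of the diagonal. Hence they vanish on $S\times S$. Near any $s_0$ we can therefore find a holomorphic, nowhere vanishing $\Xi(s)$ in the kernel of $\Phi_{s_0,s}$: solve over the field of meromorphic germs, and multiply by a suitable power of the local coordinate.

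By Lemma~\ref{lem:schur}, $\Xi(s)$ is invertible and maps the range of $p_i(s)$ onto that of $p_i(s_0)^\perp$. Thus $b(s)=\Xi(s_0)^{-1}\Xi(s)$ maps the range of $p_i(s)$ onto that of $p_i(s_0)$, and
\[
b(s)\bM(s)=\bM(s_0)\diag\big(\bv^-b(s)\bv(s),\ w^-b(s)w(s)\big).
\]
Both $b(s)$ and the last factor are holomorphic and equal the identity at $s_0$. So $L$ is harmonic near $s_0$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:normal} and \ref{thm:general}}

In both theorems we can write
\[
T=T_0+B\by(1-K\by)^{-1}B'.
\]
Here $T_0,B,B',K$ are scalar matrices, $K$ is strictly upper triangular, and $\by$ is diagonal. Each diagonal entry of $\by$ is some $a_j$ or, in Theorem~\ref{thm:normal}, the inverse of a unitary $a_j$. For a monomial $y_1\cdots y_r$, take $\by=\diag(y_1,\dots,y_r)$ and the upper shift $K$. The general case follows by direct sums. Put
\begin{equation}\label{eq:lin}
\bM(z)=\begin{pmatrix}1&K&B'\\ \by&1&0\\0&-B&z-T_0\end{pmatrix}.
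\end{equation}
The upper left $2\times2$ block is invertible with $\ell=0$, and its Schur complement is $z-T$. Hence $\ell(\bM(z))=\ell(z-T)$.

Each column of the first block column has two nonzero entries, $1$ and $a_j^{\pm1}$. Assign these two rows to the index $j$, and multiply the column by $a_j$ if the exponent is $-1$. Assign the last $N$ rows to the index $1$. This makes \eqref{eq:lin} a system over $S=\C$ with $L(z)=\ell(z-T)$.

Apply Lemma~\ref{lem:factor}, and let $F$ be the finite set of values omitted by the resulting map $\zeta$. Let $\Sigma_0$ be the union of $F$ and the images $\zeta(Z)$, taken over those stable systems whose $Z$ has no interior point. It is a semialgebraic set of dimension at most one, so it lies in a real algebraic curve.

Near a point of $\C\setminus F$, choose a local inverse of $\zeta$. By \eqref{eq:factor},
\begin{equation}\label{eq:split}
2\pi N\mu_T=\mu'+\mu'',\qquad\mu'=\Delta\sum_rL_r,\qquad\mu''=\Delta\sum_m\tau\big(f_m\log|a_{j_m}-\lambda_m|\big).
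\end{equation}
By Proposition~\ref{prop:curve}, $\mu'$ is a positive measure with a locally bounded density off $\Sigma_0$. Its potential is locally Lipschitz, so a small disc of radius $r$ has $\mu'$-measure at most $Cr$. Hence $\mu'\leq C\mathcal H^1$ locally.

\begin{proof}[Proof of Theorem \ref{thm:normal}]
Let $\Gamma_j$ be the real line or the unit circle, according as $a_j$ is selfadjoint or unitary. The sets $\zeta(\lambda_m^{-1}(\Gamma_{j_m}))$ are semialgebraic of dimension at most one, because the $\lambda_m$ are nonconstant. Take a real algebraic curve $\Sigma$ containing them and $\Sigma_0$. Then $\mu''$ vanishes off $\Sigma$, which proves (i).

Away from the finitely many critical points of the $\lambda_m$, the measure $\mu''$ is a sum of biholomorphic pullbacks of measures dominated by multiples of the distributions of the $a_j$. Together with the bound $\mu'\leq C\mathcal H^1$, this proves (ii).

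If there are no atoms, then the factorization does not depend on the distributions, by Remark~\ref{rem:formal}. Each $a_j$ has infinite spectrum. So a relation $v(a_j)^*\Xi v(a_j)=0$ is equivalent to $v(t)^*\Xi v(t)=0$ for all $t\in\Gamma_j$. Hence the sets $Z$ do not depend on the distributions either, which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We use Amitsur's theorem \cite{Amitsur} that the algebra of generic $r\times r$ matrices is a domain whose nonzero elements have nonzero determinant. A nonzero polynomial does not vanish identically on $r\times r$ matrices when $r$ is large. It therefore takes an invertible value at some tuple of matrices.

For (i), it suffices by \eqref{eq:split} to show that no $\lambda_m$ occurs in \eqref{eq:factor}. Suppose that a nonconstant $\lambda$ occurs with the variable $a_j$. Let $A=(A_1,\dots,A_n)$ be a tuple of $r\times r$ matrices. By Remark~\ref{rem:formal}, $\zeta(s)$ is an eigenvalue of $Q(A)$ whenever $\lambda(s)$ is an eigenvalue of $A_j$.

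Since $\lambda$ is an open map, there is a nonempty open set of matrices $A_j$ with distinct eigenvalues $\lambda(s_1),\dots,\lambda(s_r)$, where the $\zeta(s_1),\dots,\zeta(s_r)$ are distinct. For such an $A_j$, the spectrum of $Q(A)$ is $\{\zeta(s_1),\dots,\zeta(s_r)\}$, whatever the other matrices are. Let $Q_0\neq0$ be the part of $Q$ of highest total degree in the indeterminates other than $t_j$. This degree is positive by hypothesis. Scaling those matrices to infinity shows that $Q_0(A)$ is nilpotent on an open set of tuples, and hence for all tuples. As $r$ is arbitrary, this contradicts Amitsur's theorem.

For (ii), we show that $Z$ is empty for each stable system. Suppose that $\Xi=\bigoplus_j\Xi_j$ is an invariant form at $s$, and choose $j$ with $d_j>0$. Let $v$ be the $j$th polynomial matrix at $s$. By Lemma~\ref{lem:schur}, $\Xi_j$ is invertible and maps the range of $v(a_j)$ onto its orthogonal complement. So this range has dimension $d_j/2$.

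Let $U\subset\C^{d_j}$ be the span of the columns of the coefficients of $v$. Then $\dim U\geq d_j/2$. The relation $v(a_j)^*\Xi_jv(a_j)=0$ and the linear independence hypothesis give $\Xi_jU\perp U$, so $\dim U\leq d_j/2$. Thus the range of $v(a_j)$ is that of the projection $e$ onto $U$. This gives $\Tr(p_1(s)\wedge e)=\Tr e$ with $e\neq0,1$, which contradicts stability.

For (iii), fix $z_0\in\C$ and run the proof of Lemma~\ref{lem:factor} on the constant matrix $\bM(z_0)$, with $\K=\C$. The polynomial $z_0-Q$ is invertible at some tuple of matrices, so the two excluded cases of Remark~\ref{rem:formal} do not occur. Thus $\ell(z_0-T)$ is a finite sum of real constants, determinants of stable pairs, and terms $\tau(\log|a_j-\lambda|)$. These are all finite, by Theorem~\ref{thm:pair} and the hypothesis. The logarithmic potential of $\mu_T$ is therefore finite at $z_0$, so $z_0$ is not an atom.
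\end{proof}

\begin{thebibliography}{99}

\bibitem{Amitsur} S.~A. Amitsur. The $T$-ideals of the free ring. \emph{J. London Math. Soc.}, 30:470--475, 1955.

\bibitem{BES} Z.~Bao, L.~Erd\H{o}s, and K.~Schnelli. On the support of the free additive convolution. arXiv:1804.11199, 2018.

\bibitem{Bel08} S.~T. Belinschi. The Lebesgue decomposition of the free additive convolution of two probability distributions. \emph{Probab. Theory Related Fields}, 142:125--150, 2008.

\bibitem{Bel14} S.~T. Belinschi. $L^\infty$-boundedness of density for free additive convolutions. \emph{Rev. Roumaine Math. Pures Appl.}, 59:173--184, 2014.

\bibitem{BMS} S.~T. Belinschi, T.~Mai, and R.~Speicher. Analytic subordination theory of operator-valued free additive convolution and the solution of a general random matrix problem. \emph{J. Reine Angew. Math.}, 732:21--53, 2017.

\bibitem{BSS} S.~T. Belinschi, P.~\'Sniady, and R.~Speicher. Eigenvalues of non-Hermitian random matrices and Brown measure of non-normal operators: Hermitian reduction and linearization method. \emph{Linear Algebra Appl.}, 537:48--83, 2018.

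\bibitem{BYZ} S.~T. Belinschi, Z.~Yin, and P.~Zhong. The Brown measure of a sum of two free random variables, one of which is triangular elliptic. arXiv:2209.11823, 2022.

\bibitem{BZ} H.~Bercovici and P.~Zhong. The Brown measure of a sum of two free random variables, one of which is $R$-diagonal. Preprint, 2022.

\bibitem{BL} P.~Biane and F.~Lehner. Computation of some examples of Brown's spectral measure in free probability. \emph{Colloq. Math.}, 90:181--211, 2001.

\bibitem{Brown} L.~G. Brown. Lidskii's theorem in the type II case. In \emph{Geometric methods in operator algebras (Kyoto, 1983)}, pages 1--35. Longman, 1986.

\bibitem{CKMYZ} B.~Collins, Y.~Kitagawa, A.~Miyagawa, W.~Yuan, and P.~Zhong. Brown measures and spectral convergence for arbitrary GUE polynomials. arXiv:2611.12785, 2026.

\bibitem{HL} U.~Haagerup and F.~Larsen. Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras. \emph{J. Funct. Anal.}, 176:331--367, 2000.

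\bibitem{HS} U.~Haagerup and H.~Schultz. Brown measures of unbounded operators affiliated with a finite von Neumann algebra. \emph{Math. Scand.}, 100:209--263, 2007.

\bibitem{HH} B.~C. Hall and C.-W. Ho. The Brown measure of the sum of a self-adjoint element and an imaginary multiple of a semicircular element. arXiv:2006.07168, 2020.

\bibitem{Ji} H.~C. Ji. Regularity properties of free multiplicative convolution on the positive line. arXiv preprint, 2019.

\bibitem{King} A.~D. King. Moduli of representations of finite-dimensional algebras. \emph{Quart. J. Math. Oxford}, 45:515--530, 1994.

\bibitem{LNSZ} F.~Lehner, A.~Nica, K.~Szpojankowski, and P.~Zhong. On the Brown measure of $x+\ii y$, with $x,y$ selfadjoint and $y$ free Poisson. arXiv:2512.23528, 2025.

\bibitem{MS} T.~Mai and R.~Speicher. Fuglede--Kadison determinants of matrix-valued semicircular elements. Preprint, 2024.

\bibitem{Voiculescu} D.~Voiculescu. The coalgebra of the free difference quotient and free probability. \emph{Internat. Math. Res. Notices}, (2):79--106, 2000.

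\end{thebibliography}
\end{document}
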